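\documentclass[a4paper,11pt]{article}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheoremstyle{para}{9pt}{9pt}{}{}{\bfseries}{}{.5em}{\thmnumber{#2}.\thmnote{ #3.}}
\newtheoremstyle{thm}{9pt}{9pt}{\itshape}{}{\bfseries}{}{.5em}{\thmnumber{#2}. \thmname{#1}.}
\theoremstyle{para}
\newtheorem{para}{}[subsection]
\theoremstyle{thm}
\newtheorem{theorem}[para]{Theorem}
\newtheorem{lemma}[para]{Lemma}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}
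\newcommand{\Vir}{\mathfrak{vir}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\db}{\bar{\partial}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\End}{End}

\title{Virasoro constraints for principal bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Sheaf-theoretic Virasoro constraints are linear relations between
tautological integrals on moduli spaces of sheaves and of quiver
representations. We formulate them for an arbitrary connected reductive
structure group~$G$, using a Lie algebra of Weyl-invariant logarithmic vector
fields in place of the Virasoro algebra. We prove them for every proper
Deligne--Mumford open substack of the stack of parabolic $G$-bundles on a curve
with a section of an associated bundle, where the representation has no zero
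weight.

This includes moduli of stable parabolic $G$-bundles, virtual classes of
quasimap spaces, and proper quotients of representations. For semisimple groups
and full flags, the constraints recover all tautological integrals on moduli of
parabolic bundles from the volume polynomial.
\end{abstract}

\tableofcontents

\section{Introduction}
\addtocounter{subsection}{1}

\begin{para}
\emph{Virasoro constraints} for moduli of sheaves are universal relations
between integrals of tautological classes. They originate in the work of
Moreira, Oblomkov, Okounkov, and Pandharipande~\cite{moop} on stable pairs, and
were carried over to surfaces by Moreira~\cite{moreira-hilb} and van
Bree~\cite{vanbree}. Bojko, Lim, and Moreira~\cite{blm} stated a general
conjecture, and proved it for torsion-free sheaves on curves and on surfaces
with $h^{1,0}=h^{2,0}=0$. Further cases include quiver representations, by
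Bojko~\cite{bojko} and Lim and Moreira~\cite{lm}, and parabolic vector bundles,
by Moreira~\cite{moreira-par}. See also Rasul~\cite{rasul} for Quot schemes on
curves.
\end{para}

\begin{para}
In all of this work, the structure group is a product of general linear groups.
The operators are written using Chern characters, and the main tool on curves is
wall-crossing in Joyce's vertex algebra~\cite{joyce}, which is built from direct
sums. This leaves the problem of finding and proving Virasoro constraints for
other structure groups. As far as we know, there has been no conjectural
statement for a general reductive group. Even in the linear case, the lack of a
geometric explanation of the constraints has been pointed out by Kononov, Lim,
Moreira, and Pi~\cite{klmp}.

We solve this problem over curves, for all connected reductive groups. The proof
constructs the operators geometrically, and uses neither a stability condition
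nor wall-crossing. We do not treat bases of higher dimension.
\end{para}

\begin{para}[The operators]
Let $G$ be a connected reductive group, with Cartan subalgebra~$\ft$, Weyl
group~$W$, and roots~$\Phi$. Let $V$ be a representation with no zero weight,
possibly $V=0$. We consider the Lie algebra $\Vir(G,V)$ of $W$-invariant
polynomial vector fields on~$\ft$ tangent to the weight hyperplanes of~$V$. To
each such field~$\xi$, we attach an operator
\[
  L_\xi=R_\xi+T_\xi
\]
on the algebra of tautological classes, where $R_\xi$ is a derivation and $T_\xi$
is multiplication by an explicit class. For example, for $G$-bundles without
further structure on a curve of genus~$g$, the class $T_\xi$ is the
characteristic class
\[
  (1-g)\Bigl(\dv\xi+\sum_{\alpha\in\Phi}\frac{\alpha\circ\xi}{\alpha}\Bigr)
\]
of the universal bundle at a point of the curve. When $G=\mathrm{GL}_n$, the
fields $\sum_a x_a^{k+1}\,\partial/\partial x_a$ give the operators
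of~\cite{blm}. We also define odd operators, which depend on a class in
$\HH^{0,1}$ of the curve.
\end{para}

\begin{para}[The constraints]
Let $\cM$ be the stack of $G$-bundles on a smooth projective curve, with
parabolic reductions at finitely many points and a section of the bundle
associated to~$V$. Our main result, Theorem~\ref{thm-main}, states that
\[
  \int_{[M]^\vir}L_\xi(D)=0
\]
for every proper Deligne--Mumford open substack $M\subset\cM$, every
$\xi\in\Vir(G,V)$, and every tautological class~$D$. When $M$ is unobstructed,
Theorem~\ref{thm-der} shows that $R_\xi$ comes from a derivation of
$\HH^\bullet(M;\CC)$. For quiver moduli, an action of this kind was constructed
in~\cite{lm}.
\end{para}

\begin{para}[Reconstruction]
For $G$ semisimple and $V=0$, the constraints give a recursion which reduces all
tautological integrals to a small family of them. With full flags, this family
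is the volume polynomial; see Theorem~\ref{thm-rec}.

Exponentiating the constraints gives the change of variables that
Witten~\cite{witten} performed in the path integral of two-dimensional
Yang--Mills theory. Witten's formulae for moduli of flat connections are theorems
of Jeffrey and Kirwan~\cite{jk}, Meinrenken~\cite{meinrenken}, and Teleman and
Woodward~\cite{tw}. We do not use them, and we obtain the change of variables on
every proper~$M$.
\end{para}

\begin{para}[The proof]
Following Kapranov~\cite{kapranov} and Markarian~\cite{markarian}, we regard the
Dolbeault complex of a complex manifold~$Y$ as the algebra of functions on the
shifted tangent bundle $T_Y[-1]$. When $Y$ parametrizes $G$-bundles, evaluating
$\xi$ on the Atiyah class gives a vector field on $T_Y[-1]$. We show that it acts
on tautological classes as~$R_\xi$, and that its divergence is~$T_\xi$. The
constraint is then integration by parts along the fibres of $T_Y[-1]$. Virtual
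classes are handled by computing the action of this vector field on a Thom form.
The general tools are in \S\ref{sec-tools}, and the proof is in
\S\ref{sec-proof}.
\end{para}

\section{Virasoro operators}

\subsection{Logarithmic vector fields}

\begin{para}[Notations]\label{para-not}
We work over~$\CC$, and cohomology has complex coefficients. Fix a connected
reductive group~$G$ with maximal torus~$T$, Lie algebras $\ft\subset\fg$, Weyl
group~$W$, and roots~$\Phi$. Fix a finite-dimensional representation $(V,\rho)$
such that $V^T=0$. Sums over the weights~$\mu$ of~$V$ are taken with
multiplicity.

Let $S=\CC[\ft]^W\simeq\CC[\fg]^G$, with free homogeneous generators
$f_1,\dotsc,f_\ell$. Let $\Omega$ be the $S$-module of $W$-equivariant polynomial
maps $\ft\to\ft^*$. By Solomon~\cite{solomon}, it is free on
$df_1,\dotsc,df_\ell$, so it is the module of K\"ahler differentials of~$S$.
\end{para}

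\begin{para}[The Lie algebra]
Define $\Vir(G,V)$ to be the space of $W$-equivariant polynomial maps
$\xi\colon\ft\to\ft$ such that
\[
  q_\mu=\frac{\mu\circ\xi}{\mu}
\]
is a polynomial for every weight~$\mu$ of~$V$. These are logarithmic vector
fields in the sense of Saito~\cite{saito}. They form a Lie algebra, and an
$S$-module of rank~$\ell$. For a root~$\alpha$, the function
$q_\alpha=(\alpha\circ\xi)/\alpha$ is a polynomial by $W$-equivariance.

Write $\partial_\xi$ for the derivative along~$\xi$ of a function with values in
a fixed vector space. In particular, $\partial_\xi$ acts on~$\Omega$ by
differentiating coefficients; this is not the Lie derivative. Set
\begin{equation}\label{eq-abt}
  a_\xi=\dv\xi+\sum_{\alpha\in\Phi}q_\alpha\in S,\qquad
  b_\xi=\sum_\mu q_\mu\in S,\qquad
  \theta_\xi=\sum_\mu q_\mu\,d\mu\in\Omega.
\end{equation}
\end{para}

\begin{para}[Extension to $\fg$]\label{para-ext}
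Since $\Omega$ is generated by the $df_j$, each of its elements extends to a
$G$-equivariant polynomial map $\fg\to\fg^*$. The extension is unique, because
such a map sends $\ft$ to $(\fg^*)^T=\ft^*$, and the conjugates of~$\ft$ are
dense. Using an invariant non-degenerate form, each $\xi\in\Vir(G,V)$ likewise
extends uniquely to an equivariant polynomial map $\xi\colon\fg\to\fg$. These
extensions are compatible with~$\partial_\xi$.

If $H\supset T$ is a parabolic or Levi subgroup, then the $H$-conjugates of~$\ft$
are dense in the Lie algebra of~$H$, so $\xi$ preserves this Lie algebra.
\end{para}

\begin{lemma}\label{lem-A}
For $\xi\in\Vir(G,V)$, there is a $G$-equivariant polynomial map
$A\colon\fg\to\End(V)$ with
\begin{equation}\label{eq-A}
  \rho(\xi(x))=A(x)\,\rho(x).
\end{equation}
For $x\in\ft$, the derivative $d\xi_x$ acts on $\fg_\alpha$ by $q_\alpha(x)$. For
all $x,y\in\fg$, we have
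\begin{equation}\label{eq-traces}
\begin{aligned}
  \tr(d\xi_x)&=a_\xi(x),&\qquad \tr(d\xi_x\circ\ad y)&=0,\\
  \tr A(x)&=b_\xi(x),& \tr(A(x)\rho(y))&=\theta_\xi(x)(y).
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
Since $V^T=0$, the expression $A(x)=\rho(\xi(x))\rho(x)^{-1}$ defines an
equivariant rational map. It is enough to show that it is regular in codimension
one. The map $\fg\to\ft/W$ is flat~\cite{kostant}, so we need only consider
points~$x$ whose semisimple part $x_{\mathrm s}$ lies in~$\ft$, on exactly one
hyperplane~$\mathfrak z$ among the root and weight hyperplanes. Let $\fl$ be the
centralizer of~$x_{\mathrm s}$. The action map $G\times\fl\to\fg$ is smooth at
$(1,x)$, so it is enough to show that $A|_\fl$ is regular at~$x$.

If $\mathfrak z$ is not a root hyperplane, then $\fl=\ft$, and $A|_\ft$ acts on
the $\mu$-weight space by the polynomial~$q_\mu$. Otherwise,
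$\fl=\mathfrak z\oplus\mathfrak{sl}_2$. By equivariance, the
$\mathfrak{sl}_2$-component of $\xi(z+y)$ is $h(z+y)\,y$ for a polynomial~$h$
on~$\fl$. Decompose $V$ into weight spaces for~$\mathfrak z$. On the zero weight
space, we have $A|_\fl=h\cdot\mathrm{id}$. On the others, $\rho(x)$ is
invertible. Hence $A|_\fl$ is regular at~$x$.

Equivariance gives $d\xi_x([y,x])=[y,\xi(x)]$, which implies the statement
on~$\fg_\alpha$. By \S\ref{para-ext}, it is enough to check \eqref{eq-traces} for
$x,y\in\ft$, where it follows from \eqref{eq-abt} and $q_{-\alpha}=q_\alpha$.
\end{proof}

\subsection{Moduli spaces}

\begin{para}[The setting]\label{para-setting}
In addition to $G$ and $V$, we fix the following data:
\begin{itemize}
\item A connected smooth projective curve $C$ of genus $g$, with distinct points
$p_1,\dotsc,p_m$, where $m\geq0$.
\item Parabolic subgroups $P_1,\dotsc,P_m$ containing $T$. We write $\fp_i$ for
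the Lie algebra, $W_i\subset W$ for the Weyl group, and $\Phi_i$ for the set of
weights of $\fg/\fp_i$.
\item A vector bundle $E$ on $C$, of rank $r$.
\end{itemize}
Let $\cM=\cM(E)$ be the stack of triples $(\cP,(\cP_i),\phi)$, where $\cP$ is a
$G$-bundle on~$C$, $\cP_i$ is a reduction of $\cP|_{p_i}$ to~$P_i$, and $\phi$ is
a section of $V_\cP\otimes E$. We use the same letters for the universal objects,
and write $\pi$ for projections along~$C$.

The deformation complex of such a triple is
\begin{equation}\label{eq-def}
  \bigl[\,\ad^{\mathrm{par}}(\cP)\xrightarrow{\ a\,\mapsto\,a\phi\ }V_\cP\otimes E\,\bigr]
\end{equation}
in degrees $0$ and $1$, where $\ad^{\mathrm{par}}(\cP)$ is the sheaf of sections
of $\ad(\cP)$ whose value at each $p_i$ lies in $\ad(\cP_i)$. The triple is
\emph{unobstructed} if the second hypercohomology of \eqref{eq-def} vanishes.
This always holds when $V=0$.

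The complex $\mathrm R\pi_*(V_\cP\otimes E)$ gives a perfect obstruction theory
for~$\cM$ relative to the smooth stack of parabolic bundles. Thus every
Deligne--Mumford open substack $M\subset\cM$ of finite type has a virtual
class~$[M]^\vir$.
\end{para}

\begin{para}[The descendent algebra]
Let $\DD_C$ be the free graded commutative algebra on symbols $f_j(\gamma)$,
linear in $\gamma\in\HH^\bullet(C)$, of degree $2\deg f_j+\deg\gamma-2$. There is
a unique algebra homomorphism
\[
  S\longrightarrow\DD_C\otimes\HH^\bullet(C),\qquad f\longmapsto\tilde f,
\]
such that $\int_C\tilde f_j\,\gamma=f_j(\gamma)$. We write
$f(\gamma)=\int_C\tilde f\,\gamma$ for all $f\in S$, and $\pt\in\HH^2(C)$ for the
class of a point. Let $S_i=\CC[\ft]^{W_i}\simeq\CC[\fp_i]^{P_i}$. The
\emph{descendent algebra} is
\[
  \DD=\DD_C\otimes S_1\otimes\dotsb\otimes S_m,
\]
and $f^{(i)}\in\DD$ denotes the image of $f\in S_i$.

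There is a homomorphism $\DD\to\HH^\bullet(\cM)$ sending $\tilde f$ and $f^{(i)}$
to the characteristic classes $f(\cP)$ and $f(\cP_i)$. Here, a weight corresponds
to the first Chern class of its associated line bundle. The images of the
$f_j(\gamma)$ are the classes of Atiyah and Bott~\cite{ab}. We omit this
homomorphism from the notation.
\end{para}

\begin{para}[Hodge components]
For $f\in S$, write
\[
  \tilde f=\langle f\rangle+\langle df\rangle,\qquad
  \langle f\rangle\in\DD\otimes\HH^{0,\bullet}(C),\quad
  \langle df\rangle\in\DD\otimes\HH^{1,\bullet}(C).
\]
Since $\HH^{1,\bullet}(C)$ is an ideal of square zero, the first component is a
homomorphism, and the second is a derivation along it. It therefore extends to a
map $\theta\mapsto\langle\theta\rangle$ on all of~$\Omega$, with
$\langle f\theta\rangle=\langle f\rangle\langle\theta\rangle$.
\end{para}

\subsection{Virasoro constraints}

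\begin{para}[The operators]\label{para-op}
To treat even and odd operators together, we adjoin a constant $\varepsilon$ of
degree~$-1$, with $\varepsilon^2=0$. Let
\[
  \lambda=1\qquad\text{or}\qquad\lambda=\varepsilon\beta,\quad\beta\in\HH^{0,1}(C),
\]
and set $\lambda_0=1$ or $\lambda_0=0$, respectively. For $\xi\in\Vir(G,V)$, let
$R_{\xi,\lambda}$ be the even $\CC[\varepsilon]$-linear derivation of
$\DD[\varepsilon]$ such that
\begin{equation}\label{eq-R}
  R_{\xi,\lambda}\langle f\rangle=\lambda\,\langle\partial_\xi f\rangle,\qquad
  R_{\xi,\lambda}\langle\theta\rangle=\lambda\,\langle\partial_\xi\theta\rangle,\qquad
  R_{\xi,\lambda}f^{(i)}=\lambda_0\,(\partial_\xi f)^{(i)}.
\end{equation}
The cases $f=f_j$ and $\theta=df_j$ define it on the generators of~$\DD_C$, and
the other cases of the first two formulae follow from the Leibniz rule. Define
\begin{equation}\label{eq-T}
  T_{\xi,\lambda}=
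  \lambda_0\biggl((1-g)\,a_\xi(\pt)-\chi(E)\,b_\xi(\pt)
  -\sum_{i=1}^m\Bigl(\sum_{\alpha\in\Phi_i}q_\alpha\Bigr)^{(i)}\biggr)
  -r\int_C\lambda\,\langle\theta_\xi\rangle,
\end{equation}
and $L_{\xi,\lambda}=R_{\xi,\lambda}+T_{\xi,\lambda}$. We drop $\lambda$ from the
notation when $\lambda=1$.

We have $[L_\xi,L_{\xi'}]=L_{[\xi,\xi']}$. Indeed, $\xi\mapsto\partial_\xi$ is a
Lie algebra action on $S$, $S_i$, and~$\Omega$, and the functions $\dv\xi$,
$q_\alpha=\partial_\xi\log\alpha$, and $q_\mu=\partial_\xi\log\mu$ are
$1$-cocycles in~$\xi$.
\end{para}

\begin{theorem}\label{thm-main}
In the setting of\/ \S\ref{para-setting}, let $M\subset\cM$ be an open substack
which is a proper Deligne--Mumford stack. Then
\[
  \int_{[M]^\vir}L_{\xi,\lambda}(D)=0
\]
for all $\xi\in\Vir(G,V)$, all $\lambda$ as in \S\ref{para-op}, and all
$D\in\DD$.
\end{theorem}

\begin{theorem}\label{thm-der}
Suppose in addition that all points of $M$ are unobstructed. Then for each
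$\xi\in\Vir(G,V)$, the map $\DD\to\HH^\bullet(M)$ intertwines $R_\xi$ with a
derivation of\/ $\HH^\bullet(M)$. In particular, $\Vir(G,V)$ preserves the ideal
of tautological relations, and acts on the tautological ring of~$M$.
\end{theorem}

Both theorems are proved in \S\ref{subsec-end}.

\section{The shifted tangent bundle}\label{sec-tools}

Throughout this section, $Y$ is a Hausdorff complex orbifold of dimension~$n$,
not necessarily compact or effective. The constant $\varepsilon$ is adjoined to
all coefficients.

\subsection{Divergence}

\begin{para}[Vector fields]
Let $\cA$ be the sheaf of smooth forms on~$Y$, with differential~$\db$, where
forms of type $(p,q)$ are placed in degree $q-p$. It is a sheaf of commutative
dg~algebras resolving $\bigoplus_p\Omega_Y^p[p]$. For local holomorphic
coordinates~$y_j$, let $\iota_j$ be contraction with $\partial/\partial y_j$.
This is a derivation of degree~$1$ which anticommutes with~$\db$.

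Let $\cD\simeq\cA\otimes T_Y[-1]$ be the dg $\cA$-module of derivations locally
of the form $\delta=\sum_j\delta^j\iota_j$, with differential
$[\db,\delta]=\sum_j(\db\delta^j)\,\iota_j$. These derivations are linear over
smooth functions. They therefore also act on forms on $Y$ or $Y\times C$ with
values in any vector bundle.

Let $\kappa=\sum_j\kappa^j\iota_j$ be a closed global section of~$\cD$ of
degree~$0$. Its \emph{Jacobian} is the endomorphism
\[
  J_\kappa\colon\cD\longrightarrow\cD,\qquad
  \delta\longmapsto\sum_j\delta(\kappa^j)\,\iota_j
\]
of dg $\cA$-modules. It is independent of the coordinates, since $\delta$
annihilates functions. The \emph{divergence} of~$\kappa$ is the supertrace
of~$J_\kappa$. As the $\iota_j$ are odd, it is
\[
  \dv\kappa=-\sum_j\iota_j(\kappa^j).
\]
\end{para}

\begin{lemma}\label{lem-parts}
For every compactly supported form $\sigma$ on~$Y$, we have
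\[
  \int_Y\bigl(\kappa(\sigma)+(\dv\kappa)\,\sigma\bigr)=0.
\]
\end{lemma}

\begin{proof}
The $\kappa^j$ are odd, so the integrand is locally
$-\sum_j\iota_j(\kappa^j\sigma)$. This has no component of type $(n,n)$.
\end{proof}

\subsection{Traces}

\begin{para}\label{para-trace}
If $K$ is a perfect complex on~$Y$, then $\cA\otimes^{\mathrm L}K$ is dualizable
in the derived category of dg $\cA$-modules. Its endomorphisms thus have traces
in $\HH^0(Y,\cA)$. Traces are invariant under homotopy and quasi-isomorphism, and
are additive for an endomorphism of a short exact sequence of dg~modules;
see~\cite[Ch.~V, \S3]{illusie}. The trace of $J_\kappa$ is the class
of~$\dv\kappa$.

For a holomorphic vector bundle $F$ on $Y\times C$, let $\cB(F)$ be the direct
image on~$Y$ of the sheaf of $F$-valued forms whose holomorphic degree along~$C$
is zero, with differential~$\db$. This dg $\cA$-module represents
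$\cA\otimes^{\mathrm L}\mathrm R\pi_*F$.

For a connection of type $(1,0)$ on~$F$ with curvature~$\Theta$, let $v_F$ be the
component of $\frac{\mathrm i}{2\pi}\Theta^{1,1}$ of holomorphic degree one
along~$C$. It represents a fixed non-zero multiple of the Atiyah class of~$F$
relative to~$Y$. The next lemma is a relative form, for curves, of the Cardy
condition; compare C\u{a}ld\u{a}raru and Willerton~\cite{cw}.
\end{para}

\begin{lemma}\label{lem-rr}
Let $B$ be a closed global section of $\cB(\End F)$ of degree~$0$. Then
\[
  \tr\bigl(B\mid\cB(F)\bigr)=\int_C\tr\bigl(B\cdot(v_F+(1-g)\,\pt)\bigr).
\]
\end{lemma}

\begin{proof}
By relative Serre duality, the dual of $\mathrm R\pi_*F$ is
$\mathrm R\pi_*(F^\vee\otimes K_C)[1]$. Let
$\Delta\colon Y\times C\to Y\times C\times C$ be the diagonal, and let
$F'=F\boxtimes_Y(F^\vee\otimes K_C)$. Evaluation is given by restricting to the
diagonal, taking the trace, and integrating over~$C$. Coevaluation is the class
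of the diagonal. Up to a universal constant, this is the image
$\zeta\in\HH^1(F')$ of $\mathrm{id}_F$ under the connecting map of
\[
  0\longrightarrow F'\longrightarrow F'(\Delta)\longrightarrow
  \Delta_*\End F\longrightarrow0.
\]
Thus the trace of $B$ is a universal multiple of
$\int_C\tr(B\cdot\Delta^*\zeta)$.

A local coordinate on~$C$ and a holomorphic frame of~$F$ determine the lift
$\mathrm{id}\cdot dw/(z-w)$ of $\mathrm{id}_F$, where $z,w$ are the two copies of
the coordinate. Under a change of frame~$h$ and a change of coordinate~$\varphi$,
the difference of the lifts restricts to the diagonal as
\[
  \lim_{w\to z}\Bigl(\frac{h(z)h(w)^{-1}\varphi'(w)}{\varphi(z)-\varphi(w)}
  -\frac1{z-w}\Bigr)\,dz
  =\Bigl(\frac{\partial h}{\partial z}\,h^{-1}-\frac{\varphi''}{2\varphi'}\Bigr)\,dz.
\]
So $\Delta^*\zeta$ is, up to sign, the relative Atiyah class plus a scalar class
from $\HH^1(C,K_C)$ which does not depend on~$F$. It follows that the trace is
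$\int_C\tr(B\cdot(c\,v_F+c'\,\pt))$, with constants $c,c'$ depending only on~$C$.
Take $Y$ to be a point and $B=\mathrm{id}$. The Riemann--Roch theorem gives $c=1$
and $c'=1-g$.
\end{proof}

\section{Proof of the constraints}\label{sec-proof}

We fix $M$, $\xi$, and $\lambda$ as in Theorem~\ref{thm-main}, and $A$ as in
Lemma~\ref{lem-A}. We represent classes on~$C$ by harmonic forms.

\subsection{A smooth ambient space}

\begin{para}\label{para-ambient}
Since $M$ is of finite type, there is a reduced divisor $\Sigma\subset C$,
disjoint from the~$p_i$, such that $\HH^1(C,V_\cP\otimes E(\Sigma))=0$ at all
points of~$M$. The stack $\cM(E(\Sigma))$ is smooth and unobstructed wherever
this vanishing holds. It contains $\cM(E)$ as the zero locus of the section
\[
  s=(s_p)_{p\in\Sigma},\qquad s_p=\phi(p).
\]
Choose a quasi-compact open substack $\mathcal Y\subset\cM(E(\Sigma))$ on which
the vanishing holds, and such that $\mathcal Y\cap\cM(E)=M$. Then $[M]^\vir$ is
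the localized Euler class of~$s$ on~$\mathcal Y$. The stack $\mathcal Y$ need not
be separated, so we replace it as follows.
\end{para}

\begin{lemma}\label{lem-nbhd}
There is a Hausdorff complex orbifold $Y$ with an \'etale map
$Y\to\mathcal Y^{\mathrm{an}}$ which is an isomorphism over~$M$.
\end{lemma}

\begin{proof}
We have $\mathcal Y=[U/\Gamma]$, where $U$ is a smooth separated scheme and
$\Gamma=\mathrm{GL}_N$. Indeed, quasi-compact open substacks of the stack of
$G$-bundles have such presentations~\cite{wang}, and the forgetful map is
schematic and separated. Let $Z\subset U$ be the preimage of~$M$. Since $M$ is
proper, $\Gamma$ acts properly on~$Z$, with compact quotient.

Choose a smooth compactly supported function $\varphi\geq0$ on~$U$ which is
positive somewhere on each orbit in~$Z$. For $z\in Z$, define a positive definite
Hermitian matrix
\[
  H(z)=\int_\Gamma\varphi(hz)\,h^*h\;dh.
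\]
We have $H(hz)=(h^*)^{-1}H(z)h^{-1}$. Thus $Z=\Gamma\times_{\mathrm U(N)}Z_0$,
where $Z_0=H^{-1}(1)$ is compact.

Restricting the integral to a large compact $\mathrm U(N)$-bi-invariant subset
of~$\Gamma$ defines a smooth $\mathrm U(N)$-equivariant map $H'$ from~$U$ to
Hermitian matrices, which agrees with~$H$ near $Z_0$ in~$Z$. At $z\in Z_0$, its
derivative sends the tangent vector $Xz$ to $-2X$ for Hermitian~$X$. Let $U_0$ be
a small invariant neighbourhood of $Z_0$ in $(H')^{-1}(1)$. Then $U_0$ is a
manifold on which $\mathrm U(N)$ acts with finite stabilizers, $U_0\cap Z=Z_0$,
and $\Gamma\times_{\mathrm U(N)}U_0\to U$ is a local diffeomorphism. Take
$Y=[U_0/\mathrm U(N)]$, with the induced complex structure.
\end{proof}

\begin{para}[Connections]\label{para-conn}
We work on one connected component of~$Y$ at a time, and write
$\cV=V_\cP\otimes E(\Sigma)$ on $Y\times C$. Choose a smooth reduction of $\cP$ to
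a maximal compact subgroup $K\subset G$, and take its Chern connection. By adding
an $\ad(\cP)$-valued $(1,0)$-form supported near the $Y\times\{p_i\}$, we obtain a
connection $\nabla$ of type $(1,0)$ which restricts to a connection on
each~$\cP_i$, and is unchanged near $Y\times\Sigma$.

Let $\Theta$ be its curvature. Write
\[
  \frac{\mathrm i}{2\pi}\,\Theta^{1,1}=u+v,\qquad
  \psi=\frac{\mathrm i}{2\pi}\,\nabla_Y\phi,
\]
where $u$ and $v$ have holomorphic degree $0$ and $1$ along~$C$, and $\nabla_Y$ is
the covariant derivative along~$Y$. In a holomorphic frame, $\Theta^{1,1}$ is
$\db$ of the connection form, so
\begin{equation}\label{eq-closed}
  \db u=0,\qquad\db v=0,\qquad\db\psi=u\phi.
\end{equation}
The entries of $u$ and $v$ are even, so we may evaluate polynomials on them. For
$f\in S$, we have $f(u+v)=f(u)+df(u)(v)$. By the K\"unneth formula, we obtain a
homomorphism from $\DD$ to the Dolbeault cohomology of~$Y$, under which
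\begin{equation}\label{eq-real}
  \langle f\rangle\longmapsto f(u),\qquad
  \langle\theta\rangle\longmapsto\theta(u)(v),\qquad
  f^{(i)}\longmapsto f(u|_{Y\times\{p_i\}}).
\end{equation}
It does not depend on the connection. We use it to regard elements of~$\DD$ as
Dolbeault classes.
\end{para}

\subsection{The vector field}\label{subsec-field}

\begin{para}[The Kodaira--Spencer map]
Let $\cB^{\mathrm{par}}\subset\cB(\ad\cP)$ consist of the forms whose pullback to
each $Y\times\{p_i\}$ takes values in $\ad(\cP_i)$. There is an exact sequence
\begin{equation}\label{eq-par}
  0\longrightarrow\cB^{\mathrm{par}}\longrightarrow\cB(\ad\cP)\longrightarrow
  \bigoplus_i\cA\otimes(\fg/\fp_i)_{\cP_i}\longrightarrow0.
\end{equation}
The direct image of the deformation complex, tensored with~$\cA$, is represented
by
\[
  \cN=\cB^{\mathrm{par}}\oplus\cB(\cV)[-1],\qquad
  d(a,b)=(\db a,\ a\phi-\db b).
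\]
An element $\delta$ of $\cA$ or $\cD$ acts on $\cN$ by
$\delta(a,b)=(\delta a,(-1)^{|\delta|}\delta b)$.

By \eqref{eq-closed}, the element $c=(u,\psi)$ is a cocycle of degree~$0$. Up to
a constant factor, its contraction with a tangent vector of~$Y$ is the Dolbeault
representative of the Kodaira--Spencer class of that vector. Since $Y$ is \'etale
over the moduli stack, and its points are unobstructed with finite stabilizers,
the map
\[
  \mathrm{KS}\colon\cD\longrightarrow\cN,\qquad\delta\longmapsto\delta(c)
\]
is a quasi-isomorphism of dg $\cA$-modules. The sheaves are fine, so it is also a
quasi-isomorphism on global sections.
\end{para}

\begin{para}[Construction]
Consider the element
\[
  c_\xi=\bigl(\lambda\,\xi(u),\ \lambda\,A(u)\,\psi\bigr)
\]
of degree~$0$. It lies in~$\cN$, because $\xi(\fp_i)\subset\fp_i$. It is a
cocycle, because $\db(A(u)\psi)=A(u)\,u\phi=\xi(u)\phi$ by \eqref{eq-A}. Hence
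there are a closed global section $\kappa$ of~$\cD$ of degree~$0$, and a global
section $\eta=(\eta_1,\eta_2)$ of~$\cN$, such that
\begin{equation}\label{eq-kappa}
  \kappa(c)=c_\xi+d\eta.
\end{equation}
In components, this reads
\begin{equation}\label{eq-kappa2}
  \kappa(u)=\lambda\,\xi(u)+\db\eta_1,\qquad
  \kappa(\psi)=\lambda\,A(u)\,\psi+\eta_1\phi-\db\eta_2.
\end{equation}
\end{para}

\begin{lemma}\label{lem-R}
For $D\in\DD$, we have $\kappa(D)=R_{\xi,\lambda}(D)$ in the Dolbeault cohomology
of\/~$Y$.
\end{lemma}

\begin{proof}
The derivation $\kappa$ annihilates $v$ and all forms pulled back from~$C$, as
they have holomorphic degree zero along~$Y$. By \eqref{eq-closed},
\eqref{eq-kappa2}, and the chain rule,
\[
  \kappa(f(u))\equiv\lambda\,(\partial_\xi f)(u),\qquad
  \kappa(\theta(u)(v))\equiv\lambda\,(\partial_\xi\theta)(u)(v)
\]
modulo $\db$-exact forms, for $f\in S$ and $\theta\in\Omega$. On
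$Y\times\{p_i\}$, both $u$ and $\eta_1$ take values in $\ad(\cP_i)$, and $\lambda$
restricts to~$\lambda_0$. So the first formula also holds there for $f\in S_i$.
Comparing with \eqref{eq-R} and \eqref{eq-real}, the two derivations agree on
generators.
\end{proof}

\begin{lemma}\label{lem-T}
In the Dolbeault cohomology of\/~$Y$, we have
\[
  \dv\kappa=T_{\xi,\lambda}-\lambda_0\,r\,|\Sigma|\,b_\xi(\pt).
\]
\end{lemma}

\begin{proof}
Define an $\cA$-linear endomorphism of~$\cN$ by
\[
  J(a,b)=\lambda\cdot\bigl(d\xi_u(a),\ A(u)\,b+(-1)^{|a|}\,dA_u(a)\,\psi\bigr).
\]
It commutes with~$d$, by \eqref{eq-closed} and the derivative of \eqref{eq-A},
which is
\[
  \rho(d\xi_x(y))=dA_x(y)\,\rho(x)+A(x)\,\rho(y).
\]
The chain rule gives $\delta(c_\xi)=J(\delta(c))$ for $\delta\in\cD$. Also,
$\iota_jc$ has holomorphic degree zero, so $\delta(\iota_jc)=0$. Applying $\delta$
to \eqref{eq-kappa}, we obtain
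\[
  \mathrm{KS}(J_\kappa(\delta))=\sum_j\delta(\kappa^j)\,\iota_jc
  =\delta(\kappa(c))=J(\mathrm{KS}(\delta))+\delta(d\eta).
\]
The map $\delta\mapsto\delta(d\eta)$ is null-homotopic, via
$\delta\mapsto(-1)^{|\delta|}\delta(\eta)$. Therefore
$\dv\kappa=\tr J_\kappa=\tr J$.

The map $J$ preserves $\cB(\cV)[-1]\subset\cN$, and acts on it by $\lambda A(u)$.
On the quotient $\cB^{\mathrm{par}}$, it acts by $\lambda\,d\xi_u$, which is an
endomorphism of the whole sequence \eqref{eq-par}. By additivity,
\[
  \tr J=\tr\bigl(\lambda\,d\xi_u\mid\cB(\ad\cP)\bigr)
  -\tr\bigl(\lambda A(u)\mid\cB(\cV)\bigr)
  -\lambda_0\sum_i\tr\bigl(d\xi_u\mid(\fg/\fp_i)_{\cP_i}\bigr).
\]
We apply Lemma~\ref{lem-rr}, with $v_{\ad\cP}=\ad v$ and
$v_\cV=\rho(v)\otimes1+1\otimes v_{E(\Sigma)}$. By \eqref{eq-traces}, the first
two traces are
\[
  \lambda_0\,(1-g)\,a_\xi(\pt)\qquad\text{and}\qquad
  \lambda_0\,\chi(E(\Sigma))\,b_\xi(\pt)+r\int_C\lambda\,\langle\theta_\xi\rangle.
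\]
The $P_i$-invariant polynomial $x\mapsto\tr(d\xi_x\mid\fg/\fp_i)$ on~$\fp_i$
restricts to $\sum_{\alpha\in\Phi_i}q_\alpha$ on~$\ft$, by Lemma~\ref{lem-A}. The
result follows from \eqref{eq-T} and $\chi(E(\Sigma))=\chi(E)+r\,|\Sigma|$.
\end{proof}

\subsection{The virtual class}\label{subsec-end}

\begin{para}[The Thom form]\label{para-thom}
For $p\in\Sigma$, choose a $K$-invariant Hermitian metric on
$F_p=V\otimes E(\Sigma)|_p$, and let $k=\dim F_p$. Replace $Y$ by a relatively
compact neighbourhood of~$M$. For a small $t>0$, the set where $|s_p|\leq t$ for
all~$p$ is then compact. Let $B_p\subset F_p$ be the open ball of radius~$t$.

Let $\mathcal C_p$ be the space of $K\times\mathrm U(1)$-invariant polynomial maps
from $\fg$ to compactly supported smooth forms on~$B_p$, where $\mathrm U(1)$
scales~$F_p$. Write $x$ and $z$ for the coordinates on $\fg$ and~$F_p$, and give
$x$ the type $(1,1)$. The Chern--Weil homomorphism $w$ from $\mathcal C_p$ to
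forms on $Y=Y\times\{p\}$ is given in local $K$-frames by
\[
  x\mapsto u,\qquad z\mapsto s_p,\qquad dz\mapsto\nabla s_p=-2\pi\mathrm i\,\psi,
  \qquad\bar z\mapsto\bar s_p,\qquad d\bar z\mapsto\overline{\nabla s_p}.
\]
The $(0,1)$-part of the equivariant differential is $\mathsf d=\db+\iota$, where
$\iota$ is the contraction with $\iota(dz)=-2\pi\mathrm i\,\rho(x)z$ and
$\iota(d\bar z)=0$. We have $w\circ\mathsf d=\db\circ w$.

Let $\mathrm{Th}_p\in\mathcal C_p$ be the equivariant Thom form of Mathai and
Quillen~\cite{mq}, with the Gaussian replaced by a function of small compact
support; see~\cite[\S\S1.6, 7.7]{bgv}. It is equivariantly closed and has
integral~$1$. It is a Berezin integral over $F_p\oplus\bar F_p$, in which a term
of degree~$j$ in~$x$ has form type $(k-j,k-j)$. Hence it has pure type $(k,k)$,
and is $\mathsf d$-closed.

Set $\tau=\prod_{p\in\Sigma}w(\mathrm{Th}_p)$. This is a closed, compactly
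supported form of pure type, which represents the pullback of the Thom class
by~$s$. It is thus Poincar\'e dual to the image of $[M]^\vir$ in~$Y$;
see~\cite[\S19.2]{fulton}. It follows that
\begin{equation}\label{eq-int}
  \int_{[M]^\vir}D=\int_Y\sigma\,\tau
\end{equation}
for any Dolbeault representative $\sigma$ of $D\in\DD$. Indeed, by Stokes'
theorem, the right-hand side does not depend on the representative. Using Chern
connections on $\cP$ and on the Levi quotients of the~$\cP_i$, we may represent
the generators of~$\DD$ by closed forms of pure type, and these also represent
their de~Rham classes.
\end{para}

\begin{lemma}\label{lem-thom}
The form $\kappa(\tau)-\lambda_0\,r\,|\Sigma|\,b_\xi(\pt)\,\tau$ is $\db$ of a
compactly supported form.
\end{lemma}

\begin{proof}
Fix $p\in\Sigma$. We first claim that integration over~$B_p$ is a
quasi-isomorphism $(\mathcal C_p,\mathsf d)\to(S,0)$. By Serre duality on the
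Stein manifold~$B_p$, the group $\HH^{a,b}_{\mathrm c}(B_p)$ vanishes for
$b\neq k$, and for $b=k$ it is dual to the space of holomorphic $(k-a)$-forms. The
only $\mathrm U(1)$-invariant holomorphic forms are the constants. So integration
is a quasi-isomorphism from the $\mathrm U(1)$-invariant compactly supported
Dolbeault complex to~$\CC$. The claim follows by tensoring with $\CC[\fg]$,
filtering by the degree in~$dz$, and averaging over~$K$.

Let $\varrho$ be the derivation of~$\mathcal C_p$ with $\varrho(x)=\xi(x)$ and
$\varrho(dz)=A(x)\,dz$, which annihilates $d\bar z$ and functions on~$B_p$. It
commutes with $\mathsf d$ by \eqref{eq-A}. The component of $\mathrm{Th}_p$ of top
form degree does not depend on~$x$, so $\varrho$ multiplies it by
$\tr(A(x)\mid F_p)=r\,b_\xi(x)$. By the claim,
\begin{equation}\label{eq-th}
  \varrho(\mathrm{Th}_p)-r\,b_\xi\,\mathrm{Th}_p\in\mathsf d\,\mathcal C_p.
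\end{equation}

Next, let $h$ be the odd derivation along~$w$ with $h(x)=\eta_1$ and
$h(dz)=2\pi\mathrm i\,\eta_2$, restricted to $Y\times\{p\}$, which annihilates
$d\bar z$ and functions on~$B_p$. Then
\[
  \kappa\circ w-\lambda_0\,w\circ\varrho=\db\circ h+h\circ\mathsf d.
\]
Indeed, both sides are derivations along~$w$, so we may compare them on the
coordinates in a local $K$-frame, using the covariant~$\db$. They agree on $x$ and
$dz$ by \eqref{eq-kappa2}, and they vanish on $z$, $\bar z$, and~$d\bar z$.

Together with \eqref{eq-th}, this shows that
$\kappa(w(\mathrm{Th}_p))-\lambda_0\,r\,b_\xi(u)\,w(\mathrm{Th}_p)$ is $\db$ of a
form supported where $|s_p|\leq t$. On $Y\times\{p\}$, the form $b_\xi(u)$
represents $b_\xi(\pt)$. The lemma follows from the Leibniz rule for the
product~$\tau$.
\end{proof}

\begin{para}[Proof of Theorem~\ref{thm-main}]
Let $\sigma$ be a Dolbeault representative of~$D$. Lemma~\ref{lem-parts}, applied
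to $\sigma\tau$, gives
\[
  \int_Y\kappa(\sigma)\,\tau+\int_Y(\dv\kappa)\,\sigma\,\tau+\int_Y\sigma\,\kappa(\tau)=0.
\]
By Lemmas \ref{lem-R}, \ref{lem-T}, and~\ref{lem-thom}, and by \eqref{eq-int}, the
three terms are the integrals over $[M]^\vir$ of
\[
  R_{\xi,\lambda}(D),\qquad
  \bigl(T_{\xi,\lambda}-\lambda_0\,r\,|\Sigma|\,b_\xi(\pt)\bigr)D,\qquad
  \lambda_0\,r\,|\Sigma|\,b_\xi(\pt)\,D.
\]
Their sum is $L_{\xi,\lambda}(D)$. \qed
\end{para}

\begin{para}[Proof of Theorem~\ref{thm-der}]
When $M$ is unobstructed, \S\ref{para-conn} and \S\ref{subsec-field} apply with
$Y=M$ and $\Sigma=\varnothing$. Since $M$ is smooth and proper, the Hodge
decomposition identifies its Dolbeault cohomology with $\HH^\bullet(M)$ as a ring,
compatibly with the maps from~$\DD$. By Lemma~\ref{lem-R} with $\lambda=1$, the
derivation induced by~$\kappa$ has the required property. \qed
\end{para}

\section{Reconstruction}

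In this section, $G$ is semisimple, $V=0$, and $M$ is as in
Theorem~\ref{thm-main}. Thus $M$ is smooth, and $\Vir(G,0)$ consists of all
$W$-invariant polynomial vector fields.

\subsection{The recursion}

\begin{para}
Fix a non-degenerate quadratic form $Q\in S$, and let $\omega=Q(1)\in\DD$ be the
associated class of degree~$2$. Let $\DD_\pt\subset\DD$ be the subalgebra
generated by the classes $f(\pt)$ and~$f^{(i)}$.

For each $\theta\in\Omega$, there is a unique $\xi\in\Vir(G,0)$ with
$\partial_\xi\,dQ=\theta$, since $dQ\colon\ft\to\ft^*$ is a linear isomorphism. We
denote it by~$\theta^\sharp$.
\end{para}

\begin{theorem}\label{thm-rec}
For $\theta\in\Omega$ and $D\in\DD$, we have
\begin{equation}\label{eq-rec}
  \int_M\mathrm e^\omega\,\Bigl(\int_C\lambda\,\langle\theta\rangle\Bigr)\,D
  =-\int_M\mathrm e^\omega\,L_{\theta^\sharp,\lambda}(D).
\end{equation}
These relations determine a linear map $\Pi\colon\DD\to\DD_\pt$, independent
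of~$M$, such that
\[
  \int_M\mathrm e^\omega D=\int_M\mathrm e^\omega\,\Pi(D).
\]
In particular, if $m\geq1$ and all $P_i$ are Borel subgroups, then every
tautological integral on~$M$ is determined by the volume polynomial
\[
  (\mu_1,\dotsc,\mu_m)\longmapsto
  \int_M\exp\bigl(\omega+\mu_1^{(1)}+\dotsb+\mu_m^{(m)}\bigr),\qquad\mu_i\in\ft^*.
\]
\end{theorem}

\begin{proof}
We have $R_{\theta^\sharp,\lambda}(\omega)=\int_C\lambda\,\langle\theta\rangle$,
so \eqref{eq-rec} is Theorem~\ref{thm-main} applied to $\mathrm e^\omega D$.

Choose an ordered basis of $\HH^\bullet(C)$ consisting of classes of pure type.
Define the \emph{length} of a monomial in~$\DD$ to be its number of factors
$f_j(\gamma)$ with $\gamma\in\HH^{0,\bullet}(C)$. These factors are the K\"unneth
components of the $\langle df_j\rangle$. The operators $L_{\xi,\lambda}$ preserve
length, by \eqref{eq-R}, \eqref{eq-T}, and $\theta_\xi=0$. Given a monomial of
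positive length, apply \eqref{eq-rec} to its first such factor, with $\theta=df_j$
and $\lambda=1$ or $\varepsilon\gamma$. This replaces it by monomials of smaller
length.

A monomial of length zero is the product of an element of $\DD_\pt$ and classes
$f_j(\gamma)$ with $\gamma\in\HH^{1,0}(C)$. The latter have Hodge type $(d,d-1)$,
where $d=\deg f_j$, while $\omega$ and the generators of $\DD_\pt$ have diagonal
Hodge type. So if such a factor occurs, the integral vanishes, and we discard the
monomial. This defines~$\Pi$.

For the last statement, note that $\int_MD=\int_M\mathrm e^\omega D$ when $D$ has
degree $2\dim M$. Also, $f(\pt)=f^{(1)}$ in $\HH^\bullet(M)$ for $f\in S$, and
$S_i=\CC[\ft]$ is generated by linear forms. So the integrals
$\int_M\mathrm e^\omega h$ for $h\in\DD_\pt$ are linear combinations of the
coefficients of the volume polynomial.
\end{proof}

\subsection{Change of variables}

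\begin{para}
Let $F\in S$ be the sum of $Q$ and terms of degree at least~$3$. There is a unique
formal $W$-equivariant automorphism $\varphi$ of~$\ft$ such that
$dF\circ\varphi=dQ$ as maps $\ft\to\ft^*$. It is tangent to the identity, so it is
the time-one flow of a formal invariant vector field~$\xi$ vanishing to second
order at~$0$. Then $L_\xi$ raises degrees, and Theorem~\ref{thm-main} gives
$\int_MD=\int_M\mathrm e^{L_\xi}D$, where
\[
  \mathrm e^{L_\xi}D=\exp\Bigl(\int_0^1\mathrm e^{tR_\xi}(T_\xi)\,dt\Bigr)\cdot\mathrm e^{R_\xi}D.
\]
Along the flow, $\dv\xi$ integrates to $\log\det d\varphi$, and $q_\alpha$
integrates to $\log((\alpha\circ\varphi)/\alpha)$. Moreover,
$\mathrm e^{R_\xi}F(1)=\omega$. Therefore, for $h\in\DD_\pt$,
\begin{equation}
  \int_M\mathrm e^{F(1)}\,h=\int_M\mathrm e^\omega\,(h\circ\varphi)\cdot
  \Bigl(\det d\varphi\prod_{\alpha\in\Phi}\frac{\alpha\circ\varphi}{\alpha}\Bigr)^{1-g}(\pt)
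  \cdot\prod_{i=1}^m\Bigl(\prod_{\alpha\in\Phi_i}\frac{\alpha}{\alpha\circ\varphi}\Bigr)^{(i)},
\end{equation}
where $h\circ\varphi$ denotes substitution in each factor. This is the change of
variables of Witten~\cite{witten}, now for any semisimple group, any parabolic
types, and any proper~$M$.
\end{para}

\section{Examples}

\subsection{Principal bundles}

\begin{para}[Stable parabolic bundles]
Let $G$ be semisimple and $V=0$. For parabolic weights with no strictly semistable
objects, the stable parabolic bundles of a fixed topological type form a proper
Deligne--Mumford open substack of~$\cM$; see~\cite[\S8]{ahlh}.
Theorems~\ref{thm-main}, \ref{thm-der}, and~\ref{thm-rec} all apply.

Here, $\Vir(G,0)$ is free over~$S$ on the fields $(df_j)^\sharp$, whose operators
raise the complex degree by $\deg f_j-2$. For $\mathrm G_2$, these degrees are
$0,4$. For $\mathrm E_8$, they are $0,6,10,12,16,18,22,28$.
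\end{para}

\begin{para}[Rank two]
As a check, take $G=\mathrm{PGL}_2$, $m=0$, and $g\geq2$, and let $M$ be the stack
of stable bundles of odd degree. Let the roots be $\pm2x$, and let $f=x^2$. The
usual invariant classes in degrees $2$, $4$, and~$6$ are
\[
  \mathsf a=-2f(1),\qquad\mathsf b=4f(\pt),\qquad
  \mathsf c=\int_C(\tilde f_{\mathrm{odd}})^2,
\]
where $\tilde f_{\mathrm{odd}}$ is the component in $\DD\otimes\HH^1(C)$. For
$\xi=x^3\,\partial/\partial x$, we have
\[
  R_\xi\mathsf a=\tfrac14\mathsf{ab}-\mathsf c,\qquad
  R_\xi\mathsf b=\tfrac12\mathsf b^2,\qquad
  T_\xi=\tfrac54(1-g)\,\mathsf b.
\]
The constraint for $D=\mathsf a^j\mathsf b^k$, with $j+2k=3g-5$, is
\[
  g\int_M\mathsf a^j\mathsf b^{k+1}=-2j\int_M\mathsf a^{j-1}\mathsf b^k\mathsf c,
\]
in agreement with the formula of Thaddeus~\cite{thaddeus}.
\end{para}

\subsection{Pairs and quasimaps}

\begin{para}[The linear case]
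Let $G=\mathrm{GL}_n$, let $V$ be the standard representation, and let $m=0$. For
$\gamma\in\HH^{p,\bullet}(C)$, write
$\mathrm{ch}^{\mathrm H}_j(\gamma)=\mathrm{ch}_{j+1-p}(\gamma)$. For
$\xi=\sum_ax_a^{k+1}\,\partial/\partial x_a$ with $k\geq0$, the formulae
\eqref{eq-R} and \eqref{eq-T} become
\begin{align*}
  R_\xi\,\mathrm{ch}^{\mathrm H}_j(\gamma)
  &=j(j+1)\dotsm(j+k)\,\mathrm{ch}^{\mathrm H}_{j+k}(\gamma),\\
  T_\xi&=(1-g)\sum_{i+j=k}i!\,j!\,\mathrm{ch}_i(\pt)\,\mathrm{ch}_j(\pt)
  -k!\,\mathrm{ch}^{\mathrm H}_k\bigl(\mathrm{ch}(E)\,\mathrm{td}(C)\bigr).
\end{align*}
For $E=\mathcal O_C$, these are the operators for pairs in~\cite{blm}. Moduli of
stable pairs and Quot schemes of~$E$ are examples of~$M$.
\end{para}

\begin{para}[Quasimaps]
Let $G$ and $V$ be as in \S\ref{para-not}, with $\CC[V]^G=\CC$. Choose a character
of~$G$ for which semistable points of~$V$ are stable and have trivial stabilizers.
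Take $E=\mathcal O_C$ and $m=0$. The maps $C\to[V/G]$ of a fixed degree which send
the generic point to the stable locus form a proper Deligne--Mumford open substack
of~$\cM$, by Ciocan-Fontanine, Kim, and Maulik~\cite[\S7.2]{ckm}.
Theorem~\ref{thm-main} gives constraints on its virtual class in every genus and
degree.
\end{para}

\subsection{Quotients of representations}

\begin{para}
Take $C=\mathbb P^1$, $E=\mathcal O_C$, and $m=0$. The locus where $\cP$ is trivial
is an open substack of~$\cM$ isomorphic to $[V/G]$, and the classes
$\langle\theta\rangle$ vanish on it. Thus, for any proper Deligne--Mumford open
substack $X\subset[V/G]$, we have
\begin{equation}\label{eq-git}
  \int_X\bigl(\partial_\xi f+(a_\xi-b_\xi)\,f\bigr)=0
\end{equation}
for all $f\in S$ and $\xi\in\Vir(G,V)$. The factor $a_\xi-b_\xi$ is the divergence
of~$\xi$ with respect to the rational volume form
$\prod_{\alpha}\alpha\cdot\prod_\mu\mu^{-1}\,dx$ on~$\ft$. By
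Theorem~\ref{thm-der}, the kernel of $S\to\HH^\bullet(X)$ is stable under
$\Vir(G,V)$.
\end{para}

\begin{para}[Orthosymplectic quivers]
Suppose that $G$ is a product of general linear, special orthogonal, and
symplectic groups, and that the weights of~$V$ are non-zero and of the form
$\pm x_a$ or $\pm x_a\pm x_b$ in the standard coordinates. This holds for
orthogonal and symplectic representations of an acyclic quiver with an involution.
Then $\sum_ax_a^{k+1}\,\partial/\partial x_a$ lies in $\Vir(G,V)$ for every even
$k\geq0$. Hence \eqref{eq-git}, and Theorem~\ref{thm-main} for the corresponding
quiver bundles, include constraints $L_0,L_2,L_4,\dotsc$ satisfying
$[L_j,L_k]=(k-j)\,L_{j+k}$.
\end{para}

\end{document}
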